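\documentclass[a4paper]{article}
\usepackage{a4,amssymb,amsmath,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{deff}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}
\renewcommand{\theenumi}{\textup{(\alph{enumi})}}
\renewcommand{\labelenumi}{\theenumi}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Rn}{{\mathbf{R}^n}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\al}{\alpha}
\newcommand{\de}{\delta}
\newcommand{\eps}{\varepsilon}
\newcommand{\ga}{\gamma}
\newcommand{\ka}{\kappa}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\renewcommand{\phi}{\varphi}
\newcommand{\setm}{\setminus}
\newcommand{\grad}{\nabla}
\newcommand{\W}{W^{1,p}}
\newcommand{\Wloc}{W^{1,p}_{\mathrm{loc}}}
\newcommand{\Hi}{H_{\mathrm{int}}}
\newcommand{\imp}{\ensuremath{\Rightarrow}}
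\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\capp}{cap}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator*{\essinf}{ess\,inf}
\DeclareMathOperator*{\esssup}{ess\,sup}

\begin{document}

\title{Uniform and H\"older approximation on compact sets\\
by solutions of $p$-Laplace type equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\small {\bf Abstract}.
For quasilinear equations of $p$-Laplace type with measurable coefficients,
$1<p<\infty$, and an arbitrary compact set $K\subset\Rn$, we characterize the
functions on $K$ that are limits of solutions defined near $K$.
The limits are taken uniformly, or in any H\"older norm with exponent $\al$ below
the interior H\"older exponent of the equation. For the $p$-Laplacian this
covers all $\al<1$.
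The uniform limits are exactly the continuous functions that solve the equation
in the fine interior of $K$, and in every norm we obtain a criterion of Vitushkin type.
We also describe the sets $K$ on which every function solving the equation in the interior
can be approximated, in terms of $p$-thinness for the uniform norm and of
Hausdorff content of dimension $n-p+\al(p-1)$ for the H\"older norms.
These are nonlinear counterparts of theorems of Keldysh, Deny,
Debiard--Gaveau and Mateu--Orobitg on harmonic functions.}

\medskip
\noindent{\small \emph{Key words and phrases}:
Balayage, capacity, double obstacle problem, fine topology, Hausdorff content,
H\"older approximation, $p$-harmonic function, uniform approximation.}

\medskip
\noindent{\small \emph{Mathematics Subject Classification} (2020):
Primary: 31C45. Secondary: 31C40, 35J92, 41A30.}

\section{Introduction}

This paper determines which functions on a compact set $K\subset\Rn$ can be
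approximated, uniformly or in a H\"older norm, by functions that solve
\begin{equation}\label{eq-A}
\Div\A(x,\grad u)=0
\end{equation}
in neighbourhoods of $K$. Here $n\ge2$, $1<p<\infty$, and
$\A:\Rn\times\Rn\to\Rn$ is measurable in $x$, continuous in $\xi$ and satisfies
\begin{gather*}
\A(x,\xi)\cdot\xi\ge\Lambda^{-1}|\xi|^p,\qquad |\A(x,\xi)|\le\Lambda|\xi|^{p-1},\\
(\A(x,\xi)-\A(x,\zeta))\cdot(\xi-\zeta)>0,\qquad \A(x,t\xi)=|t|^{p-2}t\A(x,\xi)
\end{gather*}
for $\xi\ne\zeta$ and $t\ne0$. Continuous weak solutions are called
\emph{$\A$-harmonic}. The model case $\A(x,\xi)=|\xi|^{p-2}\xi$ gives
the $p$-Laplace equation.

For harmonic functions the problem is classical, and it is solved by duality or by
splitting a function into a sum of localized pieces. Neither method applies to
\eqref{eq-A}, whose solutions do not form a vector space. As far as we know, the problem
has remained open for every $p\ne2$, even for the uniform norm and the $p$-Laplacian.

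There are $0<\ka\le1$ and $C_\ka\ge 1$ such that
\begin{equation}\label{eq-kappa}
\osc_{B(x,\rho)}h\le C_\ka\Bigl(\frac\rho r\Bigr)^\ka\osc_{B(x,r)}h,
\qquad 0<\rho\le r,
\end{equation}
whenever $h$ is $\A$-harmonic in $B(x,r)$, see
Heinonen--Kilpel\"ainen--Martio~\cite[Theorem~6.6]{HKM}.
For the $p$-Laplacian the interior gradient bound gives $\ka=1$.
We fix any such $\ka$, a nonempty compact set $K\subset\Rn$, and numbers
\[
0\le\al<\ka\qquad\text{and}\qquad d=n-p+\al(p-1).
\]
For a function $f$ on a set $E$, let
\[
[f]_{\al,E}=\sup_{\substack{x,y\in E\\ x\ne y}}\frac{|f(x)-f(y)|}{|x-y|^\al}
\qquad\text{and}\qquad \|f\|_{\al,E}=\sup_E|f|+[f]_{\al,E}.
\]
The little H\"older space $c^\al(E)$ consists of the bounded functions for which
the above quotient tends to $0$ uniformly as $|x-y|\to0$.
Thus $c^0(K)=C(K)$, and $\al=0$ corresponds to uniform approximation.
Every $f\in c^\al(K)$ extends to a function in $c^\al(\Rn)$.

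Let $H^\al(K)$ be the closure in $c^\al(K)$ of the restrictions to $K$ of functions that are
$\A$-harmonic in some neighbourhood of $K$. It is contained in
\[
\Hi^\al(K):=\{f\in c^\al(K): f\text{ is $\A$-harmonic in }\Int K\}.
\]
Whether the two classes coincide depends on the boundary points near which the complement
of $K$ is small in the following sense. We write $\capp_p$ for the condenser capacity
and $C_p$ for the Sobolev capacity.

\begin{deff}\label{def-gamma}
For an open ball $B$ of radius $r$, let
\[
\ga(B)=\begin{cases}
\capp_p(B\setm K,2B),&\text{if }\al=0,\\
\inf\bigl\{\sum_ir_i^d: B\setm K\subset\bigcup_iB(x_i,r_i),\ r_i\le r\bigr\},&\text{if }\al>0.
\end{cases}
\]
The \emph{$\al$-interior} $I_\al$ of $K$ consists of the points $x\in K$ at which
\[
\int_0^1\biggl(\frac{\ga(B(x,r))}{r^{d}}\biggr)^{1/(p-1)}\frac{dr}r<\infty\quad\text{if }\al=0,
\qquad
\lim_{r\to0}\frac{\ga(B(x,r))}{r^d}=0\quad\text{if }\al>0.
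\]
\end{deff}

The set $I_\al$ is Borel and contains $\Int K$. For $\al=0$ the condition says that
$\Rn\setm K$ is \emph{$p$-thin} at $x$, so $I_0$ is the usual fine interior of $K$.
If $\al>0$ and $d>0$, then $\ga(B)$ is the Hausdorff content $M^d(B\setm K)$.

\begin{thm}\label{thm-unif}
\textup{(Uniform approximation)}
The following conditions are equivalent\/\textup:
\begin{enumerate}
\item $H^0(K)=\Hi^0(K)$.
\item $C_p(I_0\setm\Int K)=0$.
\item The sets $\Rn\setm K$ and $\Rn\setm\Int K$ are $p$-thin at the same points.
\end{enumerate}
\end{thm}

In the next theorem $M^d_*$ is the lower Hausdorff content, whose definition is recalled
in Section~\ref{sec-sets}.

\begin{thm}\label{thm-holder}
\textup{(H\"older approximation)}
Let $0<\al<\ka$. If $d\le0$, then $H^\al(K)=\Hi^\al(K)$.
If $d>0$, then the following conditions are equivalent\/\textup:
\begin{enumerate}
\item $H^\al(K)=\Hi^\al(K)$.
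\item $I_\al\setm\Int K$ has $\sigma$-finite $d$-dimensional Hausdorff measure.
\item There is $L$ such that $M^d_*(B\setm\Int K)\le LM^d(B\setm K)$ for all open balls $B$.
\end{enumerate}
\end{thm}

In particular, the answer does not depend on the coefficients, and for $0<\al<\ka$ it depends
on $p$ and $\al$ only through $d$. The conditions can fail whenever $d>0$, see
Example~\ref{ex-cheese}.

Both theorems are deduced from a description of the individual functions in $H^\al(K)$.
A function in $c^\al$ need not have a gradient, so we use balayage to measure how far it is from
solving~\eqref{eq-A}.

\begin{deff}
Let $f\in C(\Rn)$ and let $B$ be an open ball. Let $u$ and $v$ be the least
$\A$-superharmonic majorants in $2B$ of $f$ and $-f$, respectively.
The \emph{flux} of $f$ in $B$ is
\[
\Phi(f,B)=\mu_u(B)+\mu_v(B),
\]
where $\mu_u=-\Div\A(x,\grad u)$ is the Riesz measure of $u$.
\end{deff}

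The following is our main result. It combines Theorems~\ref{thm-flux} and~\ref{thm-fine}.
Finely $\A$-harmonic functions are introduced in Definition~\ref{def-fine}.

\begin{thm}\label{thm-main}
There is a constant $C$, depending only on $n$, $p$, $\Lambda$, $\al$, $\ka$ and $C_\ka$,
such that the following conditions are equivalent for $f\in c^\al(\Rn)$\textup:
\begin{enumerate}
\item $f|_K\in H^\al(K)$.
\item $\Phi(f,B)\le C[f]_{\al,2B}^{p-1}\,\ga(B)$ for all open balls $B$.
\item There are $L,r_0>0$ such that $\Phi(f,B(x,r))\le L\ga(B(x,r))$ for all $x\in K$ and $r\le r_0$.
\end{enumerate}
If $\al=0$, then they hold if and only if $f$ is finely $\A$-harmonic in the fine interior of $K$.
\end{thm}

\begin{cor}\label{cor-main}
Let $0\le\al<\ka$.
\begin{enumerate}
\item \textup{(Localization)} If $f\in c^\al(K)$ and every point of $K$ lies in an open ball $B$
such that $f|_{K\cap\overline B}\in H^\al(K\cap\overline B)$, then $f\in H^\al(K)$.
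\item If $K$ has Lebesgue measure zero, then $H^\al(K)=c^\al(K)$.
\item If $n=2$ and $\R^2\setm K$ has finitely many components, then $H^\al(K)=\Hi^\al(K)$.
\end{enumerate}
\end{cor}

Our substitute for the linear methods is the double obstacle problem with obstacles
$f-\eps$ and $f+\eps$. Its solution $g_\eps$ is a Sobolev function which tends to $f$ in $c^\al(K)$
and solves \eqref{eq-A} with a signed measure $\mu_\eps$ on the right-hand side.
We show that $f$ can be approximated precisely when none of these measures charges $I_\al$.
In that case their mass can be moved off $K$ at a small cost in the norm.
Exponents $\al\ge\ka$, and in particular approximation in $C^1$, are not covered.

Let us place these results in their historical context.
For harmonic functions, Theorem~\ref{thm-unif} is due to Keldysh~\cite{Kel} and Deny~\cite{Deny},
and the description of $H^0(K)$ by fine harmonicity to Debiard--Gaveau~\cite{DG}.
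Bliedtner--Hansen~\cite{BH} and Hansen~\cite{Han} extended this theory to linear harmonic spaces.
The equivalence of (a) and (c) in Theorem~\ref{thm-holder} was proved for the Laplacian by
Mateu--Orobitg~\cite{MO}. Capacitary criteria for individual functions originate in the work of
Vitushkin~\cite{Vit} on holomorphic functions. Mazalov~\cite{Maz1,Maz2} obtained such criteria for
harmonic functions in the uniform and H\"older norms, with quantities linear in $f$
in place of our flux.

In the nonlinear theory, the thinness condition in Theorem~\ref{thm-unif} is familiar from the
stability problem for Sobolev spaces, see Adams--Hedberg~\cite[Chapter~11]{AH}.
Kilpel\"ainen--Mal\'y studied Keldysh's lemma on peak functions in~\cite{KM89} and introduced fine
solutions in~\cite{KM92}. The dimension $d$ appears in the removability theorem of
Kilpel\"ainen--Zhong~\cite{KZ}. We borrow from them the idea of estimating the Riesz measure of
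the balayage of a H\"older continuous function, as well as the energy comparison
used in Section~\ref{sec-holder}. The recent preprint~\cite{Runge} treats Runge approximation for
the $p$-Laplacian. In that complementary problem the given function already solves
the equation in an open set, and we make no use of those results.

Sections~\ref{sec-prelim} and~\ref{sec-obst} contain the basic tools and the estimates for obstacle
problems. Measures that do not charge $I_\al$ are studied in Section~\ref{sec-meas}, and
Section~\ref{sec-holder} provides a H\"older estimate for signed measure data.
Theorem~\ref{thm-main} is proved in Sections~\ref{sec-flux} and~\ref{sec-fine}. The other results
stated above are deduced from it in Section~\ref{sec-sets}.

\section{The equation and Riesz measures}\label{sec-prelim}

\emph{In the rest of the paper, $\A$, $\ka$, $\al$, $d$ and $K$ are as in the introduction, and $G\subset\Rn$
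is open. Constants denoted by $C$ depend only on $n$, $p$, $\Lambda$, $\al$, $\ka$ and $C_\ka$.
Further dependence is indicated by subscripts.}

\medskip

Balls are open, Sobolev functions are taken quasicontinuous, and q.e.\ means outside a set of
$C_p$-capacity zero. We abbreviate $\A(x,\grad u)$ to $\A(\grad u)$ and put
\[
D(u,v)=(\A(\grad u)-\A(\grad v))\cdot(\grad u-\grad v)\ge0.
\]

By a \emph{modulus} for $f$ on $E$ we mean a nondecreasing function $\om$ on $(0,\infty)$ such that
$\om(t)/t^\ka$ is nonincreasing and $|f(x)-f(y)|\le\om(|x-y|)$ for distinct $x,y\in E$.
If $f\in c^\al(E)$, then for each $\de>0$ there is $L_\de\ge1$ such that $\de t^\al+L_\de t^\ka$ is a modulus
for $f$. The infimum over $\de$ is a concave modulus satisfying
\begin{equation}\label{eq-om}
\om(t)\ge t^\ka\qquad\text{and}\qquad \om(t)=o(t^\al)\quad\text{as }t\to0.
\end{equation}
McShane's extension with this modulus, followed by multiplication by a cutoff function,
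extends each $f\in c^\al(K)$ to a compactly supported function in $c^\al(\Rn)$.
To prove convergence in $c^\al(K)$ we use that for every $t>0$,
\begin{equation}\label{eq-interp}
\|f\|_{\al,K}\le(1+2t^{-\al})\sup_K|f|
+\sup_{\substack{x,y\in K\\0<|x-y|<t}}\frac{|f(x)-f(y)|}{|x-y|^\al}.
\end{equation}

A signed Radon measure $\mu_u$ on $G$ is the \emph{Riesz measure} of $u\in\Wloc(G)$ if
\begin{equation}\label{eq-riesz}
\int\A(\grad u)\cdot\grad\phi\,dx=\int\phi\,d\mu_u
\end{equation}
for all $\phi\in C_c^\infty(G)$, and hence for all continuous $\phi\in\W(G)$ with compact support.
Supersolutions are the functions with $\mu_u\ge0$, and $u$ is a subsolution if $-u$ is a supersolution.
A continuous function is $\A$-superharmonic if and only if it is a supersolution.
The Riesz measure of a supersolution vanishes on sets of capacity zero, and \eqref{eq-riesz} then holds
for all bounded $\phi\in\W(G)$ with compact support. See \cite[Chapters~7 and~21]{HKM} for these facts.

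We need the weak Harnack inequalities from \cite[Chapter~3]{HKM}. There is $0<q\le p$ such that
\begin{alignat}{2}
\Bigl(\frac1{|B|}\int_Bv^q\,dx\Bigr)^{1/q}&\le C\essinf_Bv
&\quad&\text{for supersolutions $v\ge0$ in }4B,\label{eq-wh}\\
\esssup_Bv&\le C\Bigl(\frac1{|B|}\int_{2B}v^q\,dx\Bigr)^{1/q}
&&\text{for subsolutions $v\ge0$ in }2B.\label{eq-sup}
\end{alignat}
Let $u$ be a continuous supersolution in $G$, and let $\eta\in\W(G)$, $0\le\eta\le1$, vanish outside a compact
set $F\subset G$. Testing \eqref{eq-riesz} first with $(\sup_Fu-u)\eta^p$ and then with $\eta^p$ gives
\begin{equation}\label{eq-cacc}
\begin{aligned}
\int\eta^p|\grad u|^p\,dx&\le C\Bigl(\osc_Fu\Bigr)^p\int|\grad\eta|^p\,dx,\\
\int\eta^p\,d\mu_u&\le C\Bigl(\osc_Fu\Bigr)^{p-1}\int|\grad\eta|^p\,dx.
\end{aligned}
\end{equation}

The next three lemmas are standard consequences of monotonicity. We include the short proofs.

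\begin{lem}\label{lem-conv}
Let $u_j,u\in\Wloc(G)$.
\begin{enumerate}
\item Let $E\Subset G$ be measurable. If $\grad u_j$ is bounded in $L^p(E)$ and $\int_ED(u_j,u)\,dx\to0$,
then $\grad u_j\to\grad u$ in measure on $E$ and $\A(\grad u_j)\to\A(\grad u)$ weakly in $L^{p/(p-1)}(E)$.
\item Assume that the $u_j$ are continuous, converge to $u$ locally uniformly, and have Riesz measures
whose total variations are locally uniformly bounded. Then $\mu_{u_j}\to-\Div\A(\grad u)$ as distributions.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Every subsequence has a further subsequence along which $D(u_j,u)\to0$ a.e.\ in $E$.
At a point where this happens, the vectors $\grad u_j$ are bounded by coercivity, and strict monotonicity
shows that $\grad u$ is their only accumulation point. Boundedness in $L^{p/(p-1)}(E)$ then gives the weak convergence.

(b) For $0\le\eta\in C_c^\infty(G)$ we have
\begin{multline*}
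\int\eta^p\A(\grad u_j)\cdot\grad(u_j-u)\,dx\\
=\int\eta^p(u_j-u)\,d\mu_{u_j}-p\int\eta^{p-1}(u_j-u)\A(\grad u_j)\cdot\grad\eta\,dx.
\end{multline*}
By Young's inequality, $\grad u_j$ is locally bounded in $L^p$, and so it converges locally weakly to $\grad u$.
The right-hand side therefore tends to $0$, and so does $\int\eta^pD(u_j,u)\,dx$. Now use (a).
\end{proof}

\begin{lem}\label{lem-trunc}
Let $u\in\Wloc(G)$, $m\in\R$ and $\chi_t=\min\{1,(u-m)_+/t\}$. If
\[
\int\A(\grad u)\cdot\grad(\chi_t\phi)\,dx\le0
\quad\text{for all $t>0$ and }0\le\phi\in C_c^\infty(G),
\]
then $\max\{u,m\}$ is a subsolution in $G$.
\end{lem}

\begin{proof}
Since $\A(\grad u)\cdot\grad\chi_t\ge0$, we get $\int\chi_t\A(\grad u)\cdot\grad\phi\,dx\le0$. Let $t\to0$.
\end{proof}

The last of the three is an inequality of Lewy--Stampacchia type.

\begin{lem}\label{lem-contact}
Let $u,v\in\Wloc(G)$, and let $0\le\eta\in\W(G)$ be bounded with compact support. Assume that $u\ge v$ a.e.\ in
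$\{\eta>0\}$ and put $\eta_t=\eta(1-(u-v)_+/t)_+$. Then
\begin{equation}\label{eq-contact}
\limsup_{t\to0}\int(\A(\grad u)-\A(\grad v))\cdot\grad\eta_t\,dx\le0.
\end{equation}
In particular, if $u\ge v$ are continuous supersolutions in $G$, then $\mu_u\le\mu_v$ on $\{u=v\}$.
\end{lem}

\begin{proof}
The integral in \eqref{eq-contact} equals
\[
\int\Bigl(1-\frac{(u-v)_+}t\Bigr)_+(\A(\grad u)-\A(\grad v))\cdot\grad\eta\,dx
-\frac1t\int_{\{0<u-v<t\}}\eta D(u,v)\,dx.
\]
The subtracted term is nonnegative. At a.e.\ point of $\{u\le v\}$, either $\grad\eta=0$ or $\grad u=\grad v$,
so the first term tends to $0$ by dominated convergence.
For continuous supersolutions and smooth $\eta$, \eqref{eq-contact} reads $\int_{\{u=v\}}\eta\,d(\mu_u-\mu_v)\le0$.
\end{proof}

\section{Balayage and the double obstacle problem}\label{sec-obst}

The following notion lets us treat one and two obstacles together.

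\begin{deff}\label{def-guided}
Let $f\in C(G)$ and $-\infty<a<b\le\infty$. A bounded function $u\in\Wloc(G)$ is \emph{guided by $f$},
with constants $a$ and $b$, if $f+a\le u\le f+b$ a.e.\ and, in every ball $B\Subset G$,
the function $\max\{u,m_B\}$ is a subsolution and $\min\{u,M_B\}$ is a supersolution, where
\[
m_B=\sup_Bf+a\qquad\text{and}\qquad M_B=\inf_Bf+b.
\]
We call $\{u=f+a\}$ and $\{u=f+b\}$ the \emph{lower} and \emph{upper contact sets}.
\end{deff}

If $f\in C(G)$ is bounded, then its least $\A$-superharmonic majorant $u$ is continuous, and $\A$-harmonic
in $\{u>f\}$, by \cite[Theorem~8.14]{HKM}. The pasting lemma \cite[Lemma~7.9]{HKM} then shows that $u$ is guided
by $f$ with $a=0$ and $b=\infty$. Note also that $\inf f\le u\le\sup f$, and that changing $f$ by at most $\de$
changes $u$ by at most $\de$.

For one obstacle, part (c) below is essentially in Kilpel\"ainen--Zhong~\cite{KZ}.
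Continuity for double obstacle problems was studied in much greater generality by
Kilpel\"ainen--Ziemer~\cite{KZi}.

\begin{lem}\label{lem-guided}
Let $u$ be guided by $f$ in $G$.
\begin{enumerate}
\item The function $u$ has a continuous representative, which is a supersolution in $\{u<f+b\}$ and a subsolution
in $\{u>f+a\}$. Thus $\mu_u$ exists, $\mu_u^+$ is carried by the lower contact set, and $\mu_u^-$ by the upper one.
\item The function $u$ is $\A$-harmonic in every open set in which $f$ is $\A$-harmonic.
\item If $\om$ is a modulus for $f$ on $G$ and $B(x,20R)\subset G$, then
\[
\osc_{B(x,\rho)}u\le C\om(\rho)+C\Bigl(\frac\rho R\Bigr)^\ka\osc_Gu\quad\text{for }0<\rho\le R.
\]
\end{enumerate}
\end{lem}

\begin{proof}
If $b<\infty$, then $-u$ is guided by $-f$. Statements about the upper contact set therefore follow from
those about the lower one.

(a) Let $\lambda_-\le\lambda_+$ be the essential lower and upper limits of $u$ at $x\in G$, and suppose that they differ.
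Since $f(x)+a\le\lambda_-<\lambda_+\le f(x)+b$, we have $m_B<\lambda_+$ and $M_B>\lambda_-$ for a small ball $B\ni x$.
Let $v=\min\{u,M_B\}$. Applying \eqref{eq-wh} to $v-\essinf_{B(x,4\rho)}v$ and letting $\rho\to0$, we see that $v$, and hence $u$,
has approximate limit $\lambda_-$ at $x$. The same argument for $-\max\{u,m_B\}$ gives the approximate limit $\lambda_+$,
a contradiction. So $u$ has a continuous representative.
If $u(x)<f(x)+b$, then $u=\min\{u,M_B\}$ in small balls $B\ni x$. Likewise $u=\max\{u,m_B\}$ if $u(x)>f(x)+a$.

(b) Near a lower contact point in such a set, Lemma~\ref{lem-contact} with $v=f+a$ gives $\mu_u^+=0$.
By symmetry, $\mu_u^-=0$.

(c) We first show that if $z$ is a contact point and $B=B(z,8r)\Subset G$, then
\begin{equation}\label{eq-osc-contact}
\osc_{B(z,r)}u\le C\om(r).
\end{equation}
We may assume that $u(z)=f(z)+a$. Put $l=\inf_Bf+a$. Then $v=\min\{u,M_B\}-l$ is a nonnegative supersolution in $B$, and
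\[
v(z)\le\om(16r),\qquad 0\le(u-m_B)_+\le u-l\le v+\om(16r)\quad\text{in }B.
\]
Using \eqref{eq-wh} for $v$ on $B(z,2r)$ and then \eqref{eq-sup} for $(u-m_B)_+$, we obtain $u\le m_B+C\om(r)$ in $B(z,r)$.
As $u\ge l\ge m_B-\om(16r)$, this proves \eqref{eq-osc-contact}.

Let $t$ be the distance from $x$ to the union of the contact sets. If $t\ge R$, then $u$ is $\A$-harmonic in $B(x,R)$
and \eqref{eq-kappa} applies. Otherwise, take a contact point $z$ with $|x-z|=t$ and put $r=\max\{t,\rho\}$.
Since $B(x,r)\subset B(z,2r)$, \eqref{eq-osc-contact} gives $\osc_{B(x,r)}u\le C\om(r)$. This suffices if $\rho\ge t$.
If $\rho<t$, then \eqref{eq-kappa} yields $\osc_{B(x,\rho)}u\le C(\rho/t)^\ka\om(t)\le C\om(\rho)$.
\end{proof}

\begin{prop}\label{prop-g}
Let $f\in c^\al(\Rn)$ have compact support, and let $\Om$ be a ball such that
$\dist(K\cup\supp f,\Rn\setm\Om)>20$. For each $0<\eps\le1$ there is $g_\eps\in\W_0(\Om)$ which is guided by $f$ in $\Om$ with
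$a=-\eps$ and $b=\eps$. This function and its Riesz measure $\mu_\eps$ have the following properties.
\begin{enumerate}
\item $g_\eps|_K\in c^\al(K)$, and $\|g_\eps-f\|_{\al,K}\to0$ as $\eps\to0$.
\item $\supp\mu_\eps\subset\supp f$, and $\sup_x|\mu_\eps|(B(x,\rho))=o(\rho^d)$ as $\rho\to0$.
\item The measure $|\mu_\eps|$ vanishes on sets of capacity zero, \eqref{eq-riesz} holds for $g_\eps$ and all bounded
$\phi\in\W(\Om)$ with compact support, and
\begin{equation}\label{eq-trace}
\int\eta^p\,d|\mu_\eps|\le C_{f,\eps}\|\eta\|_{\W(\Rn)}^p
\quad\text{for continuous $\eta$ with }0\le\eta\le1.
\end{equation}
\item There is $r_\eps>0$ such that $|\mu_\eps|(B(x,r))\le\Phi(f,B(x,r))$ for all $x\in K$ and $r\le r_\eps$.
\end{enumerate}
\end{prop}

\begin{proof}
The set $\mathcal K=\{v\in\W_0(\Om):|v-f|\le\eps\text{ a.e.}\}$ is closed and convex, and it contains a mollification of $f$.
By the existence theorem for coercive monotone operators, see Kinderlehrer--Stampacchia~\cite[Section~III.1]{KS},
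there is $g=g_\eps\in\mathcal K$ such that
\[
\int\A(\grad g)\cdot\grad(v-g)\,dx\ge0\quad\text{for all }v\in\mathcal K.
\]
Let $B\Subset\Om$ be a ball, $0\le\phi\in C_c^\infty(B)$ and $\chi_t=\min\{1,(g-m_B)_+/t\}$.
If $s>0$ and $s\phi\le t$, then $g-s\chi_t\phi\in\mathcal K$. Hence $\max\{g,m_B\}$ is a subsolution in $B$ by Lemma~\ref{lem-trunc}.
Symmetrically, $\min\{g,M_B\}$ is a supersolution, and so $g$ is guided by $f$.

Let $\om$ be a modulus for $f$ satisfying \eqref{eq-om}. Lemma~\ref{lem-guided}(c) with $R=1$ gives
\begin{equation}\label{eq-osc-g}
\osc_{B(x,\rho)}g\le C_f\om(\rho)\quad\text{for }x\in K\cup\supp f\text{ and }\rho\le1,
\end{equation}
with $C_f$ independent of $\eps$. As $|g-f|\le\eps$, (a) follows from \eqref{eq-interp}.

By \eqref{eq-osc-g}, there is $r_\eps>0$ such that no ball $B(x,2r_\eps)$ with $x\in K\cup\supp f$ meets both contact sets.
In each such ball $g$ is a supersolution or a subsolution. Lemma~\ref{lem-guided}(b) shows that $\supp\mu_\eps\subset\supp f$.
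By \eqref{eq-cacc} and \eqref{eq-osc-g},
\[
|\mu_\eps|(B(x,\rho))\le C_f\om(\rho)^{p-1}\rho^{n-p}\quad\text{for }x\in\supp f\text{ and small }\rho,
\]
which gives (b). Part (c) follows from the corresponding facts for supersolutions, including \eqref{eq-cacc},
after localizing to finitely many of these balls by smooth cutoff functions.

For (d), let $B=B(x,r)$. By symmetry we may assume that $2B$ misses the upper contact set.
Then $g+\eps$ is an $\A$-superharmonic majorant of $f$ in $2B$, so the least such majorant $u$ satisfies $f\le u\le g+\eps$.
Thus $u=g+\eps$ on the lower contact set, which carries $\mu_\eps$ in $2B$.
Lemma~\ref{lem-contact} gives $|\mu_\eps|(B)\le\mu_u(B)\le\Phi(f,B)$.
\end{proof}

\section{Measures and the $\al$-interior}\label{sec-meas}

A set is \emph{finely open} if its complement is $p$-thin at each point of the set. The set $I_0$ is finely open,
see Mal\'y--Ziemer~\cite[Chapter~2]{MZ}. We use the following three facts. The first two go back to
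Hedberg--Wolff~\cite{HW}, and all three can be found in
Bj\"orn--Bj\"orn--Latvala~\cite[Theorem~1.2, Corollary~1.3 and Theorem~1.4]{BBL2}.
\begin{itemize}
\item (Choquet property) For every set $E$ and every $\de>0$ there is an open set $G$, containing all points at which
$E$ is $p$-thin, such that $C_p(E\cap G)<\de$.
\item (Kellogg property) The points of $E$ at which $E$ is $p$-thin form a set of capacity zero.
\item Quasicontinuous functions are finely continuous q.e.
\end{itemize}

\begin{lem}\label{lem-thin}
Let $\tau\ge0$ be a finite Borel measure such that $\tau(B(x,r))\le L\ga(B(x,r))$ for all $x\in K$ and $r\le r_0$.
If $\al=0$, assume also that $\int\eta^p\,d\tau\le L\|\eta\|^p_{\W(\Rn)}$ for all continuous $\eta$ with $0\le\eta\le1$.
Then $\tau(I_\al)=0$.
\end{lem}

\begin{proof}
Given $F\subset K$ and a small $r>0$, let $B_l$ denote the balls of radius $r$ centred at the points of a maximal
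$r$-separated subset of $F$. They cover $F$, and the balls $2B_l$ have bounded overlap.

\medskip
{\bf Case 1.} $\al=0$. Let $\de>0$. The Choquet property provides an open set $G\supset I_0$ and a function $\phi$ such that
$0\le\phi\le1$, $\phi=1$ in $G\setm K$ and $\|\phi\|^p_{\W(\Rn)}<\de$.
Let $F\subset G\cap K$ be compact, and take $r$ so small that all $B_l\subset G$. Let $\phi_l$ be the mean value of $\phi$ over $2B_l$.

If $\phi_l\le\frac12$, then $2(\phi-\phi_l)_+\ge1$ in $B_l\setm K$. Multiplying this function by a cutoff function and using the
Poincar\'e inequality, we get
\[
\ga(B_l)\le C\int_{2B_l}|\grad\phi|^p\,dx.
\]
So these balls have total $\tau$-measure at most $CL\de$.
To handle the others, let $\eta(x)$ be the mean value of $\phi$ over $B(x,4r)$. Then $\eta$ is continuous, $\|\eta\|^p_{\W(\Rn)}<\de$, and
$\eta\ge2^{-n-1}$ in every $B_l$ with $\phi_l>\frac12$. The union of these balls thus also has $\tau$-measure at most $CL\de$.
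Taking the supremum over $F$ gives $\tau(I_0)\le\tau(G\cap K)\le CL\de$.

\medskip
{\bf Case 2.} $\al>0$ and $d\le0$. Here $\ga(B(x,r))$ is $0$ if $B(x,r)\subset K$ and $r^d$ otherwise.
Hence $I_\al=\Int K$ and the claim is immediate.

\medskip
{\bf Case 3.} $\al>0$ and $d>0$. Let $N(E)$ be the infimum of $\sum\ell(Q)^d$ over all covers of $E$ by half-open dyadic cubes,
where $\ell(Q)$ is the side length. Then $N$ is comparable to $M^d$. Call a dyadic cube $Q$ \emph{heavy} if $N(Q\setm K)=\ell(Q)^d$.
Since $d<n$, dyadic cubes disjoint from $K$ are heavy. If $Q$ is not heavy, then nearly optimal covers of $Q\setm K$ use only smaller cubes, and so
\begin{equation}\label{eq-add}
N(Q\setm K)=\sum_{Q'}N(Q'\setm K),
\end{equation}
where $Q'$ runs through the $2^n$ children of $Q$.

Fix $\de=2^{-k}$ and a finite union $U$ of dyadic cubes of side $\de$ that contains a neighbourhood of $K$.
Let $Q_1,Q_2,\dots$ be the maximal cubes among the heavy cubes in $U$ of side at most $\de$, and put $\ell_i=\ell(Q_i)$.
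They cover $U\setm K$. Starting from the cubes of side $\de$, apply \eqref{eq-add} repeatedly and stop at heavy cubes.
This shows that $\sum_i\ell_i^d\le\de^{d-n}|U|<\infty$.

Let
\[
F=F_k=\{x\in K:\ga(B(x,t))\le ct^d\text{ for all }t\le(n+1)\de\}.
\]
If $\dist(x,Q_i)<\ell_i$, then $Q_i\subset B(x,(n+1)\ell_i)$, and hence $\ga(B(x,(n+1)\ell_i))\ge\ell_i^d/C$.
So if $c=c(n,d)>0$ is small enough, then $\dist(F,Q_i)\ge\ell_i$ for all $i$.
Consequently, a cube $Q_i$ meeting some $B_l$ has $\ell_i<r$, and it then meets at most $C$ of these balls. It follows that
\[
\tau\Bigl(\bigcup_lB_l\Bigr)\le L\sum_l\ga(B_l)\le CL\sum_{\ell_i<r}\ell_i^d\to0\quad\text{as }r\to0.
\]
Thus each $F_k$ is $\tau$-null. Since $I_\al\subset\bigcup_kF_k$, the proof is complete.
\end{proof}

In the opposite direction, a measure that does not charge $I_\al$ can be moved off $K$ without spoiling its growth.

\begin{lem}\label{lem-move}
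Let $\al>0$. Let $\mu$ be a finite signed measure with compact support in $G$ such that $|\mu|(I_\al)=0$ and
$\sup_x|\mu|(B(x,\rho))=o(\rho^d)$ as $\rho\to0$. Then there are signed measures $\nu_j$, with compact supports in $G\setm K$, such that
$\nu_j\to\mu$ weakly, $|\nu_j|(\Rn)\le|\mu|(\Rn)$ and
\begin{equation}\label{eq-nu}
|\nu_j|(B(x,\rho))\le|\mu|(B(x,3\rho))+C\rho^d/j\quad\text{for all }x\in\Rn\text{ and }\rho>0.
\end{equation}
\end{lem}

\begin{proof}
At every $x\in G\setm I_\al$, including the points outside $K$, we have
\[
\limsup_{r\to0}\frac{\ga(B(x,r))}{r^d}>0.
\]
Such a point is therefore the centre of arbitrarily small balls $B\Subset G$ with $|\mu|(\overline B)<\ga(B)/j$.
By the Vitali covering theorem for Radon measures, see Mattila~\cite[Theorem~2.8]{Mat}, there are finitely many such balls $B_i$,
with radii $r_i<1/j$, whose closures are pairwise disjoint and cover everything but a set of $|\mu|$-measure at most $1/j$.

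Choose probability measures $\sigma_i$, with compact supports in $B_i\setm K$, such that
\[
\sigma_i(B(y,\rho))\le C\rho^d/\ga(B_i)\quad\text{for all }y\in\Rn\text{ and }\rho\le r_i.
\]
For $d>0$ this is Frostman's lemma \cite[Theorem~8.8]{Mat}, and for $d\le0$ a Dirac measure will do. Put
\[
\nu_j=\sum_i\mu(\overline B_i)\sigma_i.
\]
Mass is moved by less than $2/j$ and at most $1/j$ of it is discarded, so $\nu_j\to\mu$ weakly.
Among the $B_i$ that meet $B(x,\rho)$, those with $r_i\le\rho$ have their closures in $B(x,3\rho)$.
By disjointness at most $3^n$ of them have $r_i>\rho$, and each of these contributes at most $C\rho^d/j$. This gives \eqref{eq-nu}.
\end{proof}

\section{A H\"older estimate for signed measure data}\label{sec-holder}

Kilpel\"ainen--Zhong~\cite{KZ} related H\"older continuity to the growth of the Riesz measure.
We need the following version for signed measures, with the dependence on the growth constant made explicit.

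\begin{lem}\label{lem-holder}
Let $\al>0$ and $\beta=\frac12(\al+\ka)$. Let $B=B(x,r)$, and let $\nu$ be a signed measure such that $|\nu|(B(y,t))\le Lt^d$
for all $y\in\Rn$ and $t\le4r$. Then
\begin{equation}\label{eq-dual}
\int|\phi|\,d|\nu|\le CLr^{d+1-n/p}\|\grad\phi\|_{L^p}\quad\text{for all }\phi\in C_c^\infty(B).
\end{equation}
If $h\in\W(B)$ has Riesz measure $\nu$ in $B$, then $h$ has a continuous representative, and for $\rho\le r/8$,
\begin{equation}\label{eq-holder}
\osc_{B(x,\rho)}h\le C\Bigl(\frac\rho r\Bigr)^\beta r^{1-n/p}\|\grad h\|_{L^p(B)}+CL^{1/(p-1)}\rho^\al.
\end{equation}
\end{lem}

\begin{proof}
Let $\sigma$ be the restriction of $|\nu|$ to $B$ and $p'=p/(p-1)$. The Riesz potential estimate for $\phi$ and Fubini's theorem give
\[
\int|\phi|\,d\sigma\le C\int_0^{4r}t^{-n}\int|\grad\phi(z)|\,\sigma(B(z,t))\,dz\,dt.
\]
Moreover, $\int\sigma(B(z,t))^{p'}\,dz\le C(Lt^d)^{p'-1}t^nLr^d$. By H\"older's inequality, the right-hand side above is thus at most
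\[
CLr^{d/p'}\|\grad\phi\|_{L^p}\int_0^{4r}t^{(d-n)/p}\,dt.
\]
Since $d>n-p$, this proves \eqref{eq-dual}.

Fix $y\in\frac12B$, and for $t\le r/2$ write $B_t=B(y,t)$ and $e(t)=t^{1-n/p}\|\grad h\|_{L^p(B_t)}$.
Let $w$ be $\A$-harmonic in $B_t$ with $w-h\in\W_0(B_t)$. Then $\|\grad w\|_{L^p(B_t)}\le C\|\grad h\|_{L^p(B_t)}$.
By \eqref{eq-sup} and the Poincar\'e inequality, $\osc_{B_{t/2}}w\le Ce(t)$. Hence \eqref{eq-cacc} and \eqref{eq-kappa} show that
\[
(\theta t)^{p-n}\int_{B_{\theta t}}|\grad w|^p\,dx\le C\theta^{p\ka}e(t)^p\quad\text{for }0<\theta\le\tfrac14.
\]
From \eqref{eq-dual} on $B_t$ and density we also get
\[
t^{p-n}\int_{B_t}D(h,w)\,dx=t^{p-n}\int_{B_t}\A(\grad h)\cdot\grad(h-w)\,dx\le CLt^{\al(p-1)}e(t).
\]
Young's inequality gives $|\grad h|^p\le CD(h,w)+C|\grad w|^p$, and therefore
\[
e(\theta t)^p\le C\theta^{p\ka}e(t)^p+C\theta^{p-n}Lt^{\al(p-1)}e(t).
\]
Fix $\theta$ so that the first coefficient is at most $\frac12\theta^{p\beta}$. Another use of Young's inequality yields
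$e(\theta t)\le\theta^\beta e(t)+CL^{1/(p-1)}t^\al$. As $\beta>\al$, iteration shows that
\[
e(t)\le C\Bigl(\frac tr\Bigr)^\beta r^{1-n/p}\|\grad h\|_{L^p(B)}+CL^{1/(p-1)}t^\al\quad\text{for }t\le r/2.
\]
This holds for every $y\in\frac12B$. Summing the Poincar\'e inequality over dyadic radii, as in Morrey's lemma, gives \eqref{eq-holder}.
Applying this to smaller balls gives continuity in all of $B$.
\end{proof}

\section{Approximation of individual functions}\label{sec-flux}

We can now prove the first part of Theorem~\ref{thm-main}, with one more equivalent condition.

\begin{thm}\label{thm-flux}
Conditions \textup{(a)}, \textup{(b)} and \textup{(c)} in Theorem~\ref{thm-main} are equivalent.
If $f$ has compact support and $\mu_\eps$ is as in Proposition~\ref{prop-g}, then they are also equivalent to
\begin{enumerate}
\setcounter{enumi}{3}
\item $|\mu_\eps|(I_\al)=0$ for all $0<\eps\le1$.
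\end{enumerate}
\end{thm}

\begin{proof}
(a)\imp(b) Let $h_j$ be $\A$-harmonic near $K$ with $\|h_j-f\|_{\al,K}<1/j$. Since $\al<\ka$, the function $h_j-f$ belongs to $c^\al$ on a compact
neighbourhood of $K$. Its H\"older quotient, taken to be $0$ on the diagonal, is then continuous. So $\|h_j-f\|_{\al,K'}<1/j$ for some smaller compact
neighbourhood $K'$ of $K$. Extend $h_j-f$ continuously from $K'$ to $\Rn$ without increasing the norm, by McShane's or Tietze's theorem and truncation, and add $f$.
This produces functions $f_j\in C(\Rn)$ that are $\A$-harmonic near $K$ and satisfy $\|f_j-f\|_{\al,\Rn}\to0$.

Let $B$ have radius $r$, and let $u_j$ and $u$ be the least $\A$-superharmonic majorants of $f_j$ and $f$ in $2B$. Put $L_j=[f_j]_{\al,2B}$.
By Lemma~\ref{lem-guided}(b), $\mu_{u_j}(K\cap2B)=0$. We claim that
\begin{equation}\label{eq-claim}
\mu_{u_j}(B)=\mu_{u_j}(B\setm K)\le CL_j^{p-1}\ga(B).
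\end{equation}
If $\al=0$, then $\osc_{2B}u_j\le L_j$, and \eqref{eq-claim} follows by applying \eqref{eq-cacc} to functions admissible for the capacity of
compact subsets of $B\setm K$.

If $\al>0$, then Lemma~\ref{lem-guided}(c) with $\om(t)=L_jt^\al$ gives $\osc_{B(y,\rho)}u_j\le CL_j\rho^\al$ for $y\in B$ and $\rho\le r/20$.
By \eqref{eq-cacc},
\[
\mu_{u_j}(B(y,\rho))\le CL_j^{p-1}\rho^d\quad\text{for }y\in B\text{ and }\rho\le r/40.
\]
If $B'$ is any ball of radius $\rho\le r$, then $B\cap B'$ is covered by at most $C$ balls of radius $\rho/40$ centred in $B$.
So $\mu_{u_j}(B\cap B')\le CL_j^{p-1}\rho^d$, and summing over covers of $B\setm K$ gives \eqref{eq-claim}.

Finally, $u_j\to u$ uniformly, and the measures $\mu_{u_j}$ are locally uniformly bounded by \eqref{eq-cacc}. Lemma~\ref{lem-conv}(b) shows that
\[
\mu_u(B)\le\liminf_{j\to\infty}\mu_{u_j}(B)\le C[f]_{\al,2B}^{p-1}\ga(B).
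\]
The same argument applies to $-f$.

\medskip
(b)\imp(c) Take $L>C[f]_{\al,\Rn}^{p-1}$.

\medskip
Conditions (a) and (c) are unaffected if $f$ is multiplied by a cutoff function equal to $1$ near $K$.
For the remaining implications we may therefore assume that $f$ has compact support.

\medskip
(c)\imp(d) By Proposition~\ref{prop-g}(c) and (d), Lemma~\ref{lem-thin} applies to $\tau=|\mu_\eps|$.

\medskip
(d)\imp(a) Fix $\eps$ and write $g=g_\eps$ and $\mu=\mu_\eps$. By Proposition~\ref{prop-g}(a), it is enough to show that $g|_K\in H^\al(K)$.

\medskip
{\bf Case 1.} $\al=0$. Let $G_j=\{x:\dist(x,K)<1/j\}$, and let $h_j$ be $\A$-harmonic in $G_j$ with $\phi_j:=h_j-g\in\W_0(G_j)$.
Outside $G_j$, put $\phi_j=0$ and $h_j=g$. The sequence $\phi_j$ is bounded in $\W(\Rn)$, and in $L^\infty(\Rn)$ by the maximum principle.
After passing to a subsequence, it converges weakly in $\W(\Rn)$ and strongly in $L^p(\Rn)$ to a bounded function $\phi$.

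The limit vanishes a.e., and hence q.e., in the open set $\Rn\setm K$. This set is not $p$-thin at any point outside $I_0$, and $\phi$ is finely continuous q.e.
Hence $\phi=0$ q.e.\ outside $I_0$. By (d) and Proposition~\ref{prop-g}(c), $\phi=0$ $|\mu|$-a.e., and so
\[
\int_\Om D(h_j,g)\,dx=-\int\A(\grad g)\cdot\grad\phi_j\,dx\to-\int\phi\,d\mu=0.
\]
Lemma~\ref{lem-conv}(a) gives $\grad\phi=0$. Thus $\phi_j\to0$ in $L^p(\Rn)$.

To make the convergence uniform, let $\de>0$ and choose $r\le1$ so that $\osc_{B(x,2r)}g\le\de$ for all $x\in K$.
Fix $x\in K$ and put $B=B(x,r)$ and $m=\sup_{2B}g$. Then $(h_j-m)_+\le(\phi_j)_+$ in $2B$.
The test functions in Lemma~\ref{lem-trunc}, for $h_j$ in $2B$, thus lie between $0$ and a multiple of $(\phi_j)_+$, and so they belong to $\W_0(G_j)$.
Hence $(h_j-m)_+$ is a subsolution in the whole ball $2B$, and \eqref{eq-sup} gives
\[
h_j(x)-g(x)\le\de+Cr^{-n/p}\|\phi_j\|_{L^p(\Rn)}.
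\]
The same bound holds for $g(x)-h_j(x)$. Therefore $h_j\to g$ uniformly on $K$.

\medskip
{\bf Case 2.} $\al>0$. By (d) and Proposition~\ref{prop-g}(b), Lemma~\ref{lem-move} applies to $\mu$, with an open set $G$ such that $\supp f\subset G\Subset\Om$.
By \eqref{eq-nu}, the resulting measures satisfy $|\nu_j|(B(y,t))\le Lt^d$ for $t\le4$, with $L$ independent of $j$.
Using \eqref{eq-dual} and a partition of unity, we see that they are bounded in the dual of $\W_0(\Om)$.
So there are functions $h_j$, bounded in $\W_0(\Om)$, with Riesz measures $\nu_j$. Each $h_j$ is $\A$-harmonic near $K$.

By \eqref{eq-holder}, a subsequence converges locally uniformly in $\Om$, and weakly in $\W_0(\Om)$, to some $h$.
Lemma~\ref{lem-conv}(b) shows that $\Div\A(\grad h)=\Div\A(\grad g)$. Hence $\int_\Om D(h,g)\,dx=0$, and $h=g$.

Let $\de>0$. By \eqref{eq-nu} and Proposition~\ref{prop-g}(b), there is $r\le1$ such that $|\nu_j|(B(y,t))\le\de^{p-1}t^d$ for all $y$, all $t\le4r$ and all large $j$.
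For such $j$ and $t\le r/16$, \eqref{eq-holder} gives
\[
\sup_{\substack{x,y\in K\\0<|x-y|<t}}\frac{|h_j(x)-h_j(y)|}{|x-y|^\al}\le C_{g,r}t^{\beta-\al}+C\de.
\]
Recall that $g|_K\in c^\al(K)$. Apply \eqref{eq-interp} to $h_j-g$, and let $j\to\infty$, $t\to0$ and $\de\to0$, in this order.
We conclude that $\|h_j-g\|_{\al,K}\to0$ along the subsequence.
\end{proof}

\section{Finely $\A$-harmonic functions}\label{sec-fine}

\emph{In this section $\al=0$.}

\medskip

For a finely open set $V$, let $\W_0(V)$ consist of the functions in $\W(\Rn)$ that vanish q.e.\ outside $V$.
We use the following local form of the fine solutions of Kilpel\"ainen--Mal\'y~\cite{KM92}.

\begin{deff}\label{def-fine}
A continuous function $f$ on a bounded finely open set $U$ is \emph{finely $\A$-harmonic} if every point of $U$ has a finely open neighbourhood
$V\subset U$ for which there is $v\in\W(\Rn)$ such that $v=f$ q.e.\ in $V$ and
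\[
\int\A(\grad v)\cdot\grad\phi\,dx=0\quad\text{for all }\phi\in\W_0(V).
\]
\end{deff}

Two more facts about the fine topology are needed, see \cite{KM92} and Bj\"orn--Bj\"orn--Latvala~\cite[Section~3]{BBL1}.
First, if $V$ is finely open and $x\in V$, then there is a \emph{fine cutoff function} $\eta\in\W_0(V)$ such that $0\le\eta\le1$ and $\eta=1$ in a finely open neighbourhood of $x$.
Second, by the quasi-Lindel\"of principle, every union of finely open sets agrees with a countable subunion up to a set of capacity zero.

\begin{thm}\label{thm-fine}
A function $f\in C(K)$ belongs to $H^0(K)$ if and only if it is finely $\A$-harmonic in $I_0$.
\end{thm}

\begin{proof}
Extend $f$ to a continuous function with compact support in $\Rn$.

Assume first that $h_j\to f$ uniformly on $K$, with $h_j$ $\A$-harmonic near $K$. Let $x\in I_0$.
Choose a fine cutoff function $\eta\in\W_0(I_0)$ equal to $1$ in a finely open set $V'\subset I_0$ containing $x$.
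Then choose a second one, $\zeta\in\W_0(V')$, equal to $1$ in a finely open set $V\subset V'$ containing $x$.
By \eqref{eq-cacc} with $F=K$, the functions $v_j=\eta h_j$ are bounded in $\W(\Rn)$. They therefore converge to $v=\eta f$ weakly in $\W(\Rn)$, as well as in $L^\infty(\Rn)$.
Since $\grad v_j=\grad h_j$ a.e.\ in $V'$, testing the equation for $h_j$ with $\zeta(v_j-v)$ gives
\[
\int\zeta\A(\grad v_j)\cdot\grad(v_j-v)\,dx=-\int(v_j-v)\A(\grad v_j)\cdot\grad\zeta\,dx\to0.
\]
Hence $\int_VD(v_j,v)\,dx\le\int\zeta D(v_j,v)\,dx\to0$. If $\phi\in\W_0(V)$, then $\grad\phi=0$ a.e.\ outside $V$, and Lemma~\ref{lem-conv}(a) shows that
\[
\int\A(\grad v)\cdot\grad\phi\,dx=\lim_{j\to\infty}\int\A(\grad h_j)\cdot\grad\phi\,dx=0.
\]
As $v=f$ in $V$, the function $f$ is finely $\A$-harmonic in $I_0$.

Conversely, assume that $f$ is finely $\A$-harmonic in $I_0$. Let $x\in I_0$, let $V$ and $v$ be as in Definition~\ref{def-fine}, and let $\eta\in\W_0(V)$ be a fine cutoff function at $x$.
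Apply Lemma~\ref{lem-contact} to $u=g_\eps+\eps$ and $v$. Since $\eta_t\in\W_0(V)$, we obtain from Proposition~\ref{prop-g}(c) that
\[
\limsup_{t\to0}\int\eta_t\,d\mu_\eps\le0.
\]
For $t<2\eps$ we have $\eta_t=\eta$ q.e.\ on the lower contact set of $g_\eps$, and $\eta_t=0$ q.e.\ on the upper one. Thus $\int\eta\,d\mu_\eps^+=0$, and
$\mu_\eps^+$ vanishes in a finely open neighbourhood of $x$.
This measure does not charge sets of capacity zero, so the quasi-Lindel\"of principle gives $\mu_\eps^+(I_0)=0$.
By symmetry $\mu_\eps^-(I_0)=0$, and Theorem~\ref{thm-flux} shows that $f\in H^0(K)$.
\end{proof}

\section{The approximation property (Theorems~\ref{thm-unif} and~\ref{thm-holder})}\label{sec-sets}

\emph{In this section $S=I_\al\setm\Int K$.}

\medskip

The following lemma is common to the two theorems.

\begin{lem}\label{lem-sets}
\begin{enumerate}
\item We have $H^\al(K)=\Hi^\al(K)$ if $C_p(S)=0$, and also if $d>0$ and $S$ has $\sigma$-finite $d$-dimensional Hausdorff measure.
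\item Let $B\supset K$ be a ball. Assume that $u\in\Wloc(2B)$ is locally in $c^\al$ and has a nonzero Riesz measure supported in a compact set $F\subset S$.
Then $u|_K\in\Hi^\al(K)\setm H^\al(K)$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Extend $f\in\Hi^\al(K)$ to a compactly supported function in $c^\al(\Rn)$. Then $|\mu_\eps|(\Int K)=0$ by Lemma~\ref{lem-guided}(b), and $|\mu_\eps|(S)=0$ by
Proposition~\ref{prop-g}(c) or (b). Now apply Theorem~\ref{thm-flux}.

(b) Clearly $u|_K\in\Hi^\al(K)$. Let $f=\eta u$, where $\eta\in C_c^\infty(2B)$ equals $1$ in $B$. Lemma~\ref{lem-guided}(b) gives $|\mu_\eps|(B\setm F)=0$.
If $u|_K$ belonged to $H^\al(K)$, then Theorem~\ref{thm-flux} would give $|\mu_\eps|(F)=0$.
The functions $g_\eps$, and hence their uniform limit $u$, would then be $\A$-harmonic in $B$. This contradicts $\mu_u\ne0$.
\end{proof}

To construct such a function $u$ for $\al=0$ and $p\le n$, we use the estimate of Kilpel\"ainen--Mal\'y~\cite[Theorem~1.6]{KM94}:
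if $u\ge0$ is $\A$-superharmonic in $B(y,3r)$ with Riesz measure $\nu$, then
\begin{equation}\label{eq-wolff}
C^{-1}W^\nu(y,r)\le u(y)\le C\inf_{B(y,r)}u+CW^\nu(y,2r),
\end{equation}
where
\[
W^\nu(y,r)=\int_0^r\biggl(\frac{\nu(B(y,t))}{t^{n-p}}\biggr)^{1/(p-1)}\frac{dt}t.
\]
The continuity argument in the next proof also comes from \cite{KM94}.

\begin{proof}[Proof of Theorem~\ref{thm-unif}]
(b)\imp(a) This is contained in Lemma~\ref{lem-sets}(a).

\medskip
$\neg$(b)\imp$\neg$(a) If $p>n$, then no set is $p$-thin at a point of its closure, and $S$ is empty. So $p\le n$.
The Borel set $S$ contains a compact set of positive capacity. Let $\nu_0\ne0$ be the Riesz measure of its capacitary potential in $2B$, where $B\supset K$ is a ball.
This potential is bounded, so \eqref{eq-wolff} shows that $W^{\nu_0}(\,\cdot\,,r)\to0$ pointwise on $K$ as $r\to0$.
By Egorov's theorem, the convergence is uniform on a compact set $F\subset S$ with $\nu_0(F)>0$. Let $\nu$ be the restriction of $\nu_0$ to $F$.
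If $z\in F$ is a point nearest to $y$, then $\nu(B(y,t))\le\nu_0(B(z,2t))$ for all $t$. Hence $W^\nu(\,\cdot\,,r)\to0$ uniformly in $\Rn$.

As $0\le\nu\le\nu_0$, the measure $\nu$ lies in the dual of $\W_0(2B)$. Let $u\in\W_0(2B)$ be the nonnegative $\A$-superharmonic function with Riesz measure $\nu$.
It is finite everywhere by \eqref{eq-wolff}. For $x\in2B$ and small $r$, put $m(r)=\inf_{B(x,4r)}u$. Applying \eqref{eq-wolff} to $u-m(r)$ gives
\[
0\le u(y)-m(r)\le C(u(x)-m(r))+CW^\nu(y,2r)\quad\text{for }y\in B(x,r).
\]
Lower semicontinuity shows that $m(r)\to u(x)$, and so $u$ is continuous. Lemma~\ref{lem-sets}(b) now shows that (a) fails.

\medskip
(b)\imp(c) If $\Rn\setm K$ is $p$-thin at $x$, then $x$ belongs to the finely open set $I_0$. Thus $\Rn\setm I_0$ is $p$-thin at $x$, and so is
$\Rn\setm\Int K=(\Rn\setm I_0)\cup S$. The converse follows from the inclusion $\Rn\setm K\subset\Rn\setm\Int K$.

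\medskip
(c)\imp(b) The set $\Rn\setm\Int K$ contains $S$ and is $p$-thin at each point of $S$. The Kellogg property gives $C_p(S)=0$.
\end{proof}

Now let $\al>0$ and $d>0$. For a continuous nondecreasing gauge $\psi$ with $\psi(0)=0$, let $M^\psi(E)$ be the infimum of $\sum_i\psi(r_i)$ over all covers of $E$ by balls with radii $r_i$.
The \emph{lower Hausdorff content} $M^d_*(E)$ is the supremum of $M^\psi(E)$ over all gauges such that $\psi(t)\le t^d$ for all $t$, and $\psi(t)=o(t^d)$ as $t\to0$.

We use two classical facts about Borel sets $E\subset\Rn$. By Frostman's lemma, see Carleson~\cite[Section~II]{Car}, there is a measure $\nu\ge0$ with compact support in $E$ such that
\begin{equation}\label{eq-frostman}
\nu(B(y,t))\le\psi(t)\quad\text{for all $y$ and $t$},\qquad\text{and}\qquad\nu(E)\ge M^\psi(E)/C,
\end{equation}
provided that $E$ is bounded. Moreover, $M^d_*(E)>0$ if $E$ does not have $\sigma$-finite $d$-dimensional Hausdorff measure, see Besicovitch~\cite{Bes} and Sion--Sjerve~\cite{SS}.

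\begin{proof}[Proof of Theorem~\ref{thm-holder}]
If $d\le0$, then $S$ is empty and Lemma~\ref{lem-sets}(a) applies. Assume from now on that $d>0$.

\medskip
(b)\imp(a) This is contained in Lemma~\ref{lem-sets}(a).

\medskip
(b)\imp(c) Let $\psi$ be a gauge as in the definition of $M^d_*$, and let $\nu$ satisfy \eqref{eq-frostman} for $E=B\setm\Int K$. By (b), $\nu(I_\al)=0$.
Lemma~\ref{lem-move} with $G=B$ provides measures $\nu_j\to\nu$, supported in $B\setm K$, such that $|\nu_j|(B(y,t))\le Ct^d$ for all $y$ and $t$. Hence
\[
M^\psi(E)\le C\nu(B)\le C\liminf_{j\to\infty}|\nu_j|(B\setm K)\le CM^d(B\setm K).
\]

$\neg$(b)\imp$\neg$(a) and $\neg$(c) We have $M^d_*(S)>0$. So there is a measure $\nu\ne0$, with compact support in $S$, which satisfies \eqref{eq-frostman} for some gauge as in the definition of $M^d_*$.
Let $B_0\supset K$ be a ball. By \eqref{eq-dual}, there is $u\in\W_0(2B_0)$ with Riesz measure $\nu$.
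In \eqref{eq-holder} the constant $L$ can be made arbitrarily small by taking $r$ small, and so $u$ is locally in $c^\al$. Lemma~\ref{lem-sets}(b) shows that (a) fails.

If (c) were true, then $\nu(B)\le M^d_*(B\setm\Int K)\le L\ga(B)$ for all balls $B$. Lemma~\ref{lem-thin} would give $\nu(I_\al)=0$, which is impossible.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-main}]
(a) Extend $f$ to a function in $c^\al(\Rn)$. For a ball $B'\subset B$, the quantity $\ga(B')$ is the same for $K$ and for $K\cap\overline B$.
By compactness, Theorem~\ref{thm-main}(b) for the sets $K\cap\overline B$ therefore implies Theorem~\ref{thm-main}(c) for $K$.

(b) For every ball $B$ of radius $r$ we have $|B\setm K|\le Cr^{n-d}\ga(B)$. This is clear for $\al>0$ and follows from the Poincar\'e inequality for $\al=0$.
Hence $K$ has Lebesgue density $1$ at every point of $I_\al$. So $I_\al$ and $\Int K$ are empty, and Lemma~\ref{lem-sets}(a) applies.

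(c) Each $x\in\partial K$ lies on the boundary of a component of $\R^2\setm K$. For small $r$, the set $B(x,r)\setm K$ thus contains a continuum of diameter at least $r/2$.
Since $p>1$ and $d<1$, the standard lower bounds for the capacity and content of a planar continuum give $\ga(B(x,r))\ge r^d/C$. Thus $S$ is empty.
\end{proof}

Finally, the usual Swiss cheese construction shows that approximation can fail.

\begin{example}\label{ex-cheese}
Assume that $d>0$. Let $\{x_i\}_{i=1}^\infty$ be dense in the unit ball $B_0$, and put
\[
K=\overline B_0\setm\bigcup_{i=1}^\infty B(x_i,r_i),
\]
where $\sum_ir_i^d$ is so small that $E=B_0\setm\bigcup_iB(x_i,2r_i)$ has positive Lebesgue measure. Then $\Int K$ is empty.
Let $\sigma$ be the finite measure with mass $r_i^d$ at $x_i$. If $x\in E$ and $B(x_i,r_i)$ meets $B(x,r)$, then $r_i<r$. Hence, for small $r$,
\[
\ga(B(x,r))\le C\sigma(B(x,2r)),
\]
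and the right-hand side is $O(r^n)$ for a.e.\ $x$. So $I_\al$ has positive Lebesgue measure, and $H^\al(K)\ne c^\al(K)=\Hi^\al(K)$ by Theorem~\ref{thm-unif} or~\ref{thm-holder}.
\end{example}

\end{document}
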